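\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{esint}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[The Neumann problem for higher order systems]{The Neumann problem for higher order elliptic systems in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a homogeneous system of differential operators of any order $m$, with constant coefficients, and let $\Omega\subset\R^{n+1}$ be a bounded Lipschitz domain. Assuming only that the energy $\iint_\Omega|Pu|^2$ is coercive, we prove that the Neumann problem for $P^*P$ with data $g\in L^p(\partial\Omega)$ is well posed, with
$$\|N_*(\nabla^m u)\|_{L^p(\partial\Omega)}\le C\|g\|_{L^p(\partial\Omega)},\qquad \max\Big(1,\frac{2n}{n+2}-\epsilon\Big)<p<2+\epsilon .$$
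Here $N_*$ is the non-tangential maximal operator. The assumption is also necessary. The theorem applies to every power of the Laplacian, and extends results of Verchota and Shen on the biharmonic equation. Its proof rests on a lower bound for a bilinear form of Dahlberg's type, which holds even when the energy density is not coercive on the boundary.
\end{abstract}

\maketitle

\section{Introduction \label{s1}}

In \cite{V05}, G. Verchota studied the natural boundary value problem for the plate energy
\begin{equation}\label{eq.plate}
\iint_\Omega \big((1-\rho)|\nabla^2u|^2+\rho(\Delta u)^2\big),\qquad -1/n\le\rho<1,
\end{equation}
in a bounded Lipschitz domain $\Omega\subset\R^{n+1}$. He proved that for data in $L^p$, with $p$ near $2$, the non-tangential maximal function of $\nabla^2u$ belongs to $L^p$. The values of $\rho$ in \eqref{eq.plate} are those for which the integrand is a sum of squares and the energy is coercive. Here we treat every homogeneous constant coefficient energy with these two properties, whatever its order and the number of unknowns. Let $n,m\ge1$, and set
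$$P=\sum_{|\alpha|=m}P_\alpha\partial^\alpha,\qquad P^*=(-1)^m\sum_{|\alpha|=m}P_\alpha^T\partial^\alpha,\qquad L=P^*P,$$
where the $P_\alpha$ are constant real $d'\times d$ matrices, so that $P$ acts on $\R^d$-valued functions in $\R^{n+1}$. Our only hypothesis is that
\begin{equation}\label{eq.AS}
P(\zeta)\equiv\sum_{|\alpha|=m}P_\alpha\zeta^\alpha\ \text{ is injective on }\mathbb{C}^d\text{ for every }\zeta\in\mathbb{C}^{n+1}\setminus\{0\}.
\end{equation}
By the theorem of Aronszajn and Smith \cite{Ar,Sm}, this is equivalent to the coercivity on $W^{m,2}(\Omega)$ of the form
$$E(u,\phi)\equiv\iint_\Omega Pu\cdot P\phi\,dX .$$
It implies that $\ker P$ is a finite dimensional space of polynomials.

Two more definitions are needed for the statement. For $Q\in\partial\Omega$ and a fixed large aperture $\kappa$, let
$$N_*F(Q)\equiv\sup\{|F(X)|:\ X\in\Omega,\ |X-Q|<\kappa\dist(X,\partial\Omega)\}.$$
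To an array $g=(g_\gamma)_{|\gamma|\le m-1}$ of $\R^d$-valued functions in $L^p(\partial\Omega)$ we attach the functional
$$\ell_g(\phi)\equiv\sum_{|\gamma|\le m-1}\int_{\partial\Omega}g_\gamma\cdot\partial^\gamma\phi\,d\sigma .$$
By the Hahn--Banach theorem, every bounded functional on the space of Whitney arrays in $L^{p'}(\partial\Omega)$ has this form. The Neumann problem asks for $u\in C^\infty(\Omega)$ such that
\begin{equation}\tag{N$p$}\label{Np}
\begin{cases}
Lu=0\ \text{ in }\Omega,\\
N_*(\nabla^mu)\in L^p(\partial\Omega),\\
E(u,\phi)=\ell_g(\phi)\ \text{ for all }\phi\in C^\infty(\R^{n+1},\R^d).
\end{cases}
\end{equation}

\begin{theorem}\label{t.main}
Assume \eqref{eq.AS}, and let $\Omega\subset\R^{n+1}$ be a bounded, connected Lipschitz domain. There is an $\epsilon=\epsilon(P,\Omega)>0$ with the following property. Let
$$\max\Big(1,\frac{2n}{n+2}-\epsilon\Big)<p<2+\epsilon,$$
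and let $g\in L^p(\partial\Omega)$ be such that $\ell_g$ vanishes on $\ker P$. Then \eqref{Np} has a solution satisfying
\begin{equation}\label{eq.main}
\|N_*(\nabla^mu)\|_{L^p(\partial\Omega)}\le C(P,\Omega,p)\,\|g\|_{L^p(\partial\Omega)},
\end{equation}
and any two solutions differ by an element of $\ker P$.
\end{theorem}

Condition \eqref{eq.AS} is necessary. Indeed, if $P(\zeta)b=0$ with $\zeta,b\ne0$, then the real and imaginary parts of $e^{z\zeta\cdot X}b$, $z\in\mathbb{C}$, span an infinite dimensional space of solutions with zero data. The theorem covers the polyharmonic operators ($P=\nabla^m$), anisotropic plates, and degenerate energy densities such as $\sum_i|\partial_i^mu|^2$. Complex coefficients are included by separating real and imaginary parts. In $\R^2$ and $\R^3$ the range is $1<p<2+\epsilon$, which is optimal already for the Laplacian \cite{DK}. We make no claim about the sharpness of the lower endpoint in higher dimensions.

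For the Laplacian, Theorem \ref{t.main} is due to Jerison and Kenig \cite{JK} when $p=2$, and Dahlberg and Kenig \cite{DK} obtained $1<p<2+\epsilon$ in all dimensions. The $L^2$ traction problem of elasticity was solved by Dahlberg, Kenig and Verchota \cite{DKV2}; see \cite{V86,GSS} for general elastic tensors. In higher order, the $L^2$ Dirichlet problem was solved in general by Pipher and Verchota \cite{PV,V96}. As far as we know, the higher order Neumann problem with $L^p$ data in arbitrary Lipschitz domains had been solved only for the bilaplacian. That is the result of \cite{V05}, which followed work of Cohen and Gosselin \cite{CG} in planar $C^1$ domains. Shen \cite{Sh} extended it, together with the result for the Lam\'e system, to the range of $p$ above. We refer to \cite{V10,BM} for discussions of the general problem. The results of \cite{Ag,MM} for general systems concern data of fractional smoothness, or domains whose normal has small oscillation. Barton, Hofmann and Mayboroda \cite{BHM} treat self-adjoint $t$-independent operators of any order in a half-space, but for $m\ge2$ that class is not preserved when a Lipschitz graph is flattened.

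The usual approach starts from a Rellich identity, which controls $\int_{\partial\Omega}|Pu|^2$. When $|Pu|\ge c|\nabla^mu|$ pointwise, this gives the basic boundary estimate at once, as in \cite{V05,BHM}. In general one would need a boundary coercive inequality (cf.\ \cite{V10}), bounding $\int_{\partial\Omega}|\nabla^mu|^2$ by $\int_{\partial\Omega}|Pu|^2$ for solutions. Such an inequality does not follow from \eqref{eq.AS}. For example, if $Pu=(u_{xx}-u_{tt},2u_{xt})$ in the plane, then $L=\Delta^2$, and the solution $(1+t)e^{-t}\cos x$ has $Pu=0$ on $\{t=0\}$.

We argue differently. Above a Lipschitz graph, the Neumann data of $u$, tested on the vertical derivative of another solution $v$, give
$$B(u,v)=\iint Pu\cdot\partial_tPv .$$
This is a form of the kind estimated by Dahlberg \cite{D} and Hofmann \cite{H}. Hofmann's idea is to integrate by parts in $t$, to represent the solution at height $2s$ as a layer potential of its values at height $s$, and to move that potential onto the other factor. We use it with a Cauchy formula in place of the solution operator, so that no invertibility is required. It shows that square functions and boundary norms are equivalent (a fact first proved, by another method, in \cite{DKPV}), and hence that $B$ is bounded. The new step is that $B$ is also bounded \emph{below}. We show that if $u$ has small Neumann data, then so do its conjugates $\partial_j\partial_t^{-1}u$. By iteration, $P$ applied to any repeated conjugate of $u$ is small on the boundary, and by the Nullstellensatz finitely many of these quantities determine $\nabla^mu$. Primitives in the transversal direction were used for the Dirichlet problem in \cite{DKV1,PV}, and the use of the Nullstellensatz goes back to \cite{Sm}. Our passage to $p<2$ follows the method of \cite{Sh}.

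Section \ref{s2} collects the known results that we use, together with some Green formulas. The two-sided estimate for $B$ is proved in Section \ref{s3}, and Theorem \ref{t.main} is deduced from it in Section \ref{s4}.

We close this section with some notation. Points of $\R^{n+1}$ are written $X=(x,t)$, $\partial_{n+1}=\partial_t$, and $e$ is the unit vector in the $t$ direction. The array of all derivatives of order $j$ is $\nabla^j$. The outer unit normal is $\nu$, surface measure is $\sigma$, and $\nabla_\tau F\equiv(\nu_i\partial_jF-\nu_j\partial_iF)_{i,j}$ is the array of tangential derivatives. The letter $I$, or $I(x,r)$, denotes a ball in $\R^n$, $\lambda I$ is its concentric dilate, and $\fint$ is an average. We write $[P,\eta]u=P(\eta u)-\eta Pu$. Constants $C$ may depend on $P$, on the exponents, and on the Lipschitz character of the domain, but never on any qualitative smoothness.

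\section{Results for higher order layer potentials and coercive forms \label{s2}}

The symbol $P(\xi)^TP(\xi)$ of $L$ is positive definite for real $\xi\neq0$. Thus $L$ has a two-sided fundamental matrix $\Gamma$, smooth away from the origin, with
\begin{equation}\label{eq.Gamma}
|\nabla^j\Gamma(X)|\le C_j|X|^{2m-n-1-j}\big(1+\big|\log|X|\big|\big),
\end{equation}
and such that $\nabla^{2m-1}\Gamma$ is odd and homogeneous of degree $-n$ (see \cite{MM}, Chapter 4). The following theorem therefore applies to its entries.

\begin{theorem}\label{t.CMM} \cite{CMM,HMMM}.
Let $\Omega$ be a bounded Lipschitz domain, or the region above or below a Lipschitz graph. Let $K\in C^\infty(\R^{n+1}\setminus\{0\})$ be odd and homogeneous of degree $-n$, and put $\mathcal{T}f=K*(f\sigma)$. Then, for $1<p<\infty$,
$$\|N_*\mathcal{T}f\|_{p}\le C\|f\|_{p},\qquad \iint_\Omega|\nabla\mathcal{T}f|^2\dist(X,\partial\Omega)\,dX\le C\|f\|_2^2 .$$
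\end{theorem}

For $u\in C^\infty(\overline\Omega)$, let $\mathcal{M}u\equiv P^*(1_\Omega Pu)$. This is the distribution $\phi\mapsto E(u,\phi)$ on $\R^{n+1}$. Given an array $F$ on $\partial\Omega$, we write $\mathcal{E}_j(F)$ for any distribution $\sum_{|\gamma|=j}\partial^\gamma(f_\gamma\sigma)$ in which the components of $f_\gamma$ are linear combinations of those of $F$, with constant coefficients independent of $u$ and $\Omega$.

\begin{lemma}\label{l.green}
Let $\Omega$ be as in Theorem \ref{t.CMM}, and let $u\in C^\infty(\overline\Omega)$. Then
\begin{align}
\partial^\beta(1_\Omega\partial^\alpha u)&=\partial^\alpha(1_\Omega\partial^\beta u)+\mathcal{E}_{j-1}(\nabla_\tau\nabla^{j-1}u),&&|\alpha|=|\beta|=j\geq 1,\label{eq.g0}\\
L(1_\Omega\partial^\alpha u)&=\partial^\alpha\mathcal{M}u+\mathcal{E}_{2m-1}(\nabla_\tau\nabla^{m-1}u),&&|\alpha|=m,\label{eq.g1}\\
L(1_\Omega\partial^\alpha u)&=\partial^\alpha\mathcal{M}u+\mathcal{E}_{2m-1}(\nu\otimes\nabla^{m-1}u),&&|\alpha|=m-1,\label{eq.g2}\\
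L(1_\Omega\partial^\alpha u)&=\partial^\alpha(1_\Omega Lu)+\mathcal{E}_{2m-1}(\nu\otimes\nabla^{2m-1}u),&&|\alpha|=2m-1.\label{eq.g3}
\end{align}
\end{lemma}

\begin{proof}
The divergence theorem says that $\partial_i(1_\Omega F)=1_\Omega\partial_iF-\nu_iF\sigma$. Hence
$$\partial_i(1_\Omega\partial_lF)-\partial_l(1_\Omega\partial_iF)=-(\nu_i\partial_lF-\nu_l\partial_iF)\sigma .$$
Exchanging outer and inner derivatives one pair at a time gives \eqref{eq.g0}. If instead $|\beta|=|\alpha|+1=j$, write $\partial^\beta=\partial_i\partial^{\beta'}$, exchange $\beta'$ with $\alpha$, and then move $\partial_i$ inside. The result is
\begin{equation}\label{eq.g4}
\partial^\beta(1_\Omega\partial^\alpha u)=\partial^\alpha(1_\Omega\partial^\beta u)+\mathcal{E}_{j-1}(\nu\otimes\nabla^{j-1}u).
\end{equation}
To get \eqref{eq.g1} and \eqref{eq.g2}, take $j=m$ in \eqref{eq.g0} and \eqref{eq.g4}, multiply by $P_\beta$, sum in $\beta$, and apply $P^*$. To get \eqref{eq.g3}, take $j=2m$ in \eqref{eq.g4} and sum against the coefficients of $L$.
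\end{proof}

Hypothesis \eqref{eq.AS} enters through the next result.

\begin{theorem}\label{t.smith} \cite{Sm}.
Assume \eqref{eq.AS}. There are an integer $k\ge m$ and constant matrices $C_{\beta\alpha}$ such that
\begin{equation}\label{eq.null}
\partial^\beta u=\sum_{|\alpha|=k}C_{\beta\alpha}\,\partial^\alpha Pu\qquad\text{for all $u$ and all }|\beta|=m+k .
\end{equation}
Moreover, in any bounded Lipschitz domain,
\begin{equation}\label{eq.korn}
\|u\|_{W^{m,2}(\Omega)}\le C\big(\|Pu\|_{L^2(\Omega)}+\|u\|_{L^2(\Omega)}\big).
\end{equation}
\end{theorem}

We recall why \eqref{eq.null} holds. The $d\times d$ minors of $P(\zeta)$ vanish simultaneously only at $0$, so by the Nullstellensatz the ideal that they generate contains all monomials of high degree. By Cramer's rule, each minor times the identity matrix is a left multiple of $P(\zeta)$. It remains to take real and homogeneous parts.

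Lastly, we need a real variable lemma of Shen, which we state for balls and with base exponent $2$.

\begin{lemma}\label{l.shen} \cite{Sh} (Theorem 3.2).
Let $2<s<q$, $\Lambda>1$ and $c>0$. Let $I_0$ be a ball of radius $r_0$, $F\in L^2(4I_0)$ and $h\in L^s(4I_0)$. Suppose that on each ball $I$ of radius at most $cr_0$ with $\Lambda I\subset4I_0$, we have $|F|\le F_1+F_2$, where
$$\fint_IF_1^2\le C_0\fint_{\Lambda I}|h|^2,\qquad\Big(\fint_IF_2^q\Big)^{2/q}\le C_0\fint_{\Lambda I}\big(|F|^2+|h|^2\big).$$
Then $\big(\fint_{I_0}|F|^s\big)^{1/s}\le C\big(\fint_{4I_0}|F|^2\big)^{1/2}+C\big(\fint_{4I_0}|h|^s\big)^{1/s}$.
\end{lemma}

\section{The bilinear form above a Lipschitz graph \label{s3}}

Throughout this section $D=\{t>\varphi(x)\}$, where $\varphi(0)=0$ and $\|\nabla\varphi\|_\infty\le M$, $M\ge1$. We put $\delta=t-\varphi(x)$, and for $F$ defined in $\overline D$,
$$F|_s(x)\equiv F(x,\varphi(x)+s),\qquad \tn{F}^2\equiv\iint_D|F|^2\,\frac{dX}{\delta},\qquad N^rF(x_0)\equiv\sup_{|x-x_0|<s<r}\big|F|_s(x)\big| .$$

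Let $\mathcal{S}_b$ be the space of solutions $u\in C^\infty(\overline D)$ of $Lu=0$ such that $|\nabla^ju(X)|\le C_{u,j}(1+|X|)^{-b-j}$ for every $j\ge0$. Since $|X+se|\approx|X|+s$ for $X\in\overline D$ and $s\geq 0$, the primitive
$$Ju(X)\equiv-\int_0^\infty u(X+se)\,ds$$
maps $\mathcal{S}_b$ into $\mathcal{S}_{b-1}$ when $b>1$. It commutes with derivatives, and $\partial_tJu=u$. With $k$ as in \eqref{eq.null}, we fix $a=k+n+1$ and set
$$\mathcal{S}\equiv\mathcal{S}_a,\qquad [u]\equiv\tn{\delta\nabla^{m+1}u},\qquad R_j\equiv\partial_jJ,\qquad R^\alpha\equiv R_1^{\alpha_1}\cdots R_{n+1}^{\alpha_{n+1}}.$$
Then $[\,\cdot\,]$ is a norm on $\mathcal{S}$, each $R_j$ maps $\mathcal{S}$ to itself, and $R_{n+1}$ is the identity. The decay built into $\mathcal{S}$ justifies all the integrations by parts below.

\begin{lemma}\label{l.trace}
Let $u\in\mathcal{S}$, and put $U=\nabla^{2m-1}J^{m-1}u$. Then
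\begin{equation}\label{eq.R}
[R_ju]\le C[u],
\end{equation}
\begin{equation}\label{eq.trace}
\sup_{s\ge0}\big\|\nabla^mu|_s\big\|_2\le\|N^\infty(\nabla^mu)\|_2\le C\big\|U|_0\big\|_2\approx[u].
\end{equation}
\end{lemma}

\begin{proof}
We have $\partial_tR_ju=\partial_ju$. Hardy's inequality on vertical lines, followed by interior estimates in Whitney cubes, gives
$$[R_ju]\le C\tn{\delta^2\nabla^{m+2}u}\le C[u].$$

Next we derive a Cauchy formula. Let $V\in\mathcal{S}_b$ with $b>n$, and write $Y(y)=(y,\varphi(y))$. We claim that
\begin{equation}\label{eq.cauchy}
\nabla^{2m-1}V|_s=\mathcal{C}_s\big(\nabla^{2m-1}V|_0\big),\qquad s>0,
\end{equation}
where
$$\mathcal{C}_sf(x)\equiv\int_{\R^n}K\big(Y(x)+se-Y(y)\big)\,\omega(y)f(y)\,dy .$$
Here the entries of the matrix $K$ are linear combinations of those of $\nabla^{2m-1}\Gamma$, and $\omega$ is a bounded matrix, linear in $(\nabla\varphi,-1)$. Neither depends on $V$. Indeed, by \eqref{eq.g3} there is a potential of this form whose difference from $1_D\nabla^{2m-1}V$ is annihilated by $L$ in $\R^{n+1}$. The difference is tempered, hence a polynomial. It tends to zero in the cone $\{t>2M|x|\}$, so it vanishes.

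Take $V=J^{m-1}u$. By Theorem \ref{t.CMM},
$$\|N^\infty U\|_2+\tn{\delta\nabla U}\le C\big\|U|_0\big\|_2 .$$
The entries of $\nabla^mu$ are among those of $U$, so it only remains to show that $\|U|_0\|_2\le C[u]$.

For this we use the argument of \cite{H}. Applying \eqref{eq.cauchy} to the solution $\partial_tV(\cdot+re)$ gives $\partial_tU|_{s+r}=\mathcal{C}_s(\partial_tU|_r)$. Differentiate in $s$ and then put $r=s$, to find
$$\partial_t^2U|_{2s}=(\partial_s\mathcal{C}_s)(\partial_tU|_s).$$
Integration by parts gives $U|_0=4\int_0^\infty s\,\partial_t^2U|_{2s}\,ds$. Thus, for $h\in L^2(\R^n)$,
$$\int_{\R^n}U|_0\cdot h\,dx=4\int_0^\infty\!\!\int_{\R^n}s\,\partial_tU|_s\cdot s(\partial_s\mathcal{C}_s)^*h\,\frac{dy\,ds}{s}.$$
Apart from the bounded factor $\omega(y)^T$, the function $(\partial_s\mathcal{C}_s)^*h(y)$ is the vertical derivative of a potential with kernel $K^T$, evaluated at the point $Y(y)-se$ below the graph. By Cauchy--Schwarz and Theorem \ref{t.CMM}, the right side is at most $C\tn{\delta\partial_tU}\,\|h\|_2$. Finally, the entries of $U$ are those of $\nabla^mR^\beta u$, $|\beta|=m-1$, so that $\tn{\delta\partial_tU}\le C[u]$ by \eqref{eq.R}.
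\end{proof}

For $u,v\in\mathcal{S}$ we now define
$$B(u,v)\equiv\iint_DPu\cdot\partial_tPv\,dX,\qquad \mu(u)\equiv\sup\{|B(u,v)|:\ v\in\mathcal{S},\ [v]\le1\}.$$

\begin{theorem}\label{t.form}
Assume \eqref{eq.AS}. There is a constant $C=C(P,M)$ such that
$$C^{-1}[u]\le\mu(u)\le C[u]\qquad\text{for all }u\in\mathcal{S}.$$
\end{theorem}

\begin{proof}
Let $W=PJ^mu$, so that $\partial_t^mW=Pu$ and $P^*W=0$. Apply \eqref{eq.g0} to $W$, with $\partial^\alpha=\partial_t^m$, multiply by $P_\beta^T$, and sum in $\beta$. This gives $\mathcal{M}u=\mathcal{E}_{m-1}(\nabla_\tau\nabla^{m-1}W)$. The entries of $\nabla^mW$ are those of $PR^\beta u$, $|\beta|=m$. Testing on $\partial_tv$ and using Lemma \ref{l.trace}, we obtain $|B(u,v)|\le C[u][v]$.

The lower bound comes from two identities. The first is the Rellich identity
\begin{equation}\label{eq.I}
B(u,u)=-\tfrac12\big\|Pu|_0\big\|_2^2,\qquad\text{whence}\qquad\big\|Pu|_0\big\|_2^2\le2\mu(u)[u].
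\end{equation}
For the second, fix $j\le n$. Since $\partial_tR_j=\partial_j$, we have pointwise
$$PR_ju\cdot\partial_tPv-Pu\cdot\partial_tPR_jv=\partial_t(PR_ju\cdot Pv)-\partial_j(Pu\cdot Pv).$$
Write $F=Pu|_0$ and $G=PR_ju|_0$. Integration over $D$ yields
\begin{equation}\label{eq.II}
B(R_ju,v)-B(u,R_jv)=-\int_{\R^n}\big(G+(\partial_j\varphi)F\big)\cdot Pv|_0\,dx .
\end{equation}

We use \eqref{eq.II} twice. First take $v=R_ju$. By \eqref{eq.I} the first term on the left equals $-\frac12\|G\|_2^2$, whereas the right side contains $-\|G\|_2^2$. These do not cancel, and we find
$$\tfrac12\|G\|_2^2=B(u,R_j^2u)-\int_{\R^n}(\partial_j\varphi)\,F\cdot G\,dx .$$
By \eqref{eq.R}, \eqref{eq.I} and Cauchy's inequality,
$$\|G\|_2^2\le C\mu(u)[u]+C\|F\|_2^2\le C\mu(u)[u].$$
Now let $v$ in \eqref{eq.II} be arbitrary. The bounds for $F$ and $G$, together with Lemma \ref{l.trace}, give
\begin{equation}\label{eq.step}
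\mu(R_ju)\le C\mu(u)+C\big(\mu(u)[u]\big)^{1/2}\qquad\text{for all }u\in\mathcal{S}.
\end{equation}

To finish, normalize $[u]=1$ and put $\varepsilon=\mu(u)$. We may assume that $\varepsilon\le1$. By \eqref{eq.R}, \eqref{eq.step} and induction,
$$[R^\alpha u]\le C,\qquad \mu(R^\alpha u)\le C\varepsilon^{2^{-|\alpha|}},\qquad|\alpha|\le k .$$
Applying \eqref{eq.I} to $R^\alpha u$, we get
$$\big\|PR^\alpha u|_0\big\|_2\le C\varepsilon^{2^{-k-1}},\qquad|\alpha|=k .$$
Each entry of $U=\nabla^{2m-1}\partial_t^{k-m+1}J^ku$ is a derivative of order $m+k$ of $J^ku$. By \eqref{eq.null}, it is a linear combination of the components of $\partial^\alpha PJ^ku=PR^\alpha u$, $|\alpha|=k$. Hence, by \eqref{eq.trace},
$$1=[u]\le C\big\|U|_0\big\|_2\le C\varepsilon^{2^{-k-1}},$$
which bounds $\varepsilon$ from below.
\end{proof}

We next localize this estimate. For a ball $I$ of radius $r$, let
$$T(I)\equiv\{(x,\varphi(x)+s):\ x\in I,\ 0<s<r\}.$$
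We say that $u$ \emph{has Neumann data $g$ over $I$} if $u\in C^\infty(\overline{T(I)})$ and
$$\iint_{T(I)}Pu\cdot P\phi\,dX=\sum_{|\gamma|\le m-1}\int_Ig_\gamma\cdot\partial^\gamma\phi|_0\,dx$$
for every smooth $\phi$ that vanishes near the top and the sides of $T(I)$. In particular, $Lu=0$ in $T(I)$. We shall also use the cylinders $Z_r=\{|x|<r,\ |t|<10Mr\}$ and the Lipschitz domains $D_r=D\cap Z_r$. Set $\lambda=60M$, so that $D_5\subset T(I(0,\lambda))$.

\begin{lemma}\label{l.local}
Let $I$ have radius $r\le1$, and suppose that $u$ has Neumann data $g$ over $\lambda I$. Then
$$\fint_IN^r(\nabla^mu)^2\le C\fint_{\lambda I}|g|^2+C\fint_{T(\lambda I)}|\nabla^mu|^2 .$$
\end{lemma}

\begin{proof}
Passing to $r^{-m}u(r\,\cdot)$ multiplies $g_\gamma$ by $r^{m-1-|\gamma|}\le1$, so we may take $I=I(0,1)$. Put $A=\|\nabla^mu\|_{L^2(D_5)}$. After subtracting a polynomial of degree less than $m$, we have $\|u\|_{W^{m,2}(D_5)}\le CA$. Stein's operator \cite{St} extends $u$ from $D_5$ to a smooth function, still called $u$, with $\|u\|_{W^{m,2}(\R^{n+1})}\le CA$.

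Let $\eta\in C_0^\infty(Z_4)$ equal $1$ on $Z_3$, and let $f=[L,\eta]u$. The commutator has order $2m-1$, so $\|f\|_{W^{1-m,2}}\le CA$. The unit ball centered at $-35Me$ lies in $Z_4\setminus(Z_3\cup\overline D)$. Choose a smooth $f'$ supported in this ball, with $\|f'\|_2\le CA$, whose moments of order at most $a+2m$ equal those of $f$. Then $z=\Gamma*(f-f')$ is smooth. By elliptic regularity, \eqref{eq.Gamma} and Taylor's formula,
\begin{equation}\label{eq.z}
\|z\|_{W^{m+1,2}(Z_5)}\le CA,\qquad|\nabla^jz(X)|\le C_jA|X|^{-a-j}\quad\text{for }X\notin Z_5 .
\end{equation}
Since $Lz=0$ in $Z_3$, we also have $|\nabla^mz|\le CA$ in $Z_2$. By construction, $w\equiv\eta u-z$ belongs to $\mathcal{S}$, and $u=w+z$ in $D_2$. In view of Theorem \ref{t.form} and \eqref{eq.trace}, it suffices to prove that
\begin{equation}\label{eq.muw}
\mu(w)\le C\big(\|g\|_{L^2(\lambda I)}+A\big).
\end{equation}

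Let $v\in\mathcal{S}$ with $[v]\le1$. By \eqref{eq.trace}, Poincar\'e's inequality and the trace theorem, we may subtract from $\partial_tv$ a polynomial of degree at most $m-2$ (zero if $m=1$) to obtain a function $\phi$ with
$$\|\phi\|_{W^{m-1,2}(D_5)}+\sum_{j\le m-1}\big\|\nabla^j\phi|_0\big\|_{L^2(5I)}\le C .$$
Since $P\phi=\partial_tPv$, we have, with $H=[P,\eta]u-Pz$,
$$B(w,v)=\iint_DPu\cdot P(\eta\phi)-\iint_DPu\cdot[P,\eta]\phi+\iint_DH\cdot\partial_tPv .$$
The first term is bounded by $C\|g\|_{L^2(\lambda I)}$, by the Neumann condition. The second is bounded by $CA$. We integrate the third by parts in $t$, and bound it by
$$2\sup_{s\ge0}\big\|Pv|_s\big\|_2\int_0^\infty\big\|\partial_tH|_s\big\|_2\,ds\le CA .$$
Here we have used \eqref{eq.trace}, \eqref{eq.z}, and the fact that $[P,\eta]$ has order $m-1$. This proves \eqref{eq.muw}.
\end{proof}

\section{Proof of Theorem \ref{t.main} \label{s4}}

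We begin with two further local estimates in the graph domain $D$. They use the following elementary facts, in which $I$ has radius $\rho\le r$ and $0<p<\infty$:
\begin{align}
\Big(\fint_{T(I)}|F|^{p(n+1)/n}\Big)^{n/(n+1)}&\le C\fint_{2I}(N^rF)^p,\label{eq.solid}\\
N^rF&\le N^\rho F+C\Big(\fint_{2I}(N^rF)^p\Big)^{1/p}\quad\text{on }I.\label{eq.far}
\end{align}
Both hold because $N^rF\ge\big|F|_s(x)\big|$ on $I(x,s)$ when $s<r$. For \eqref{eq.solid}, this gives
$$|T(I)\cap\{|F|>\tau\}|\le C\,|2I\cap\{N^rF>\tau\}|^{1+1/n},$$
which we integrate in $\tau$. For \eqref{eq.far}, note that if $I(x,s)$ meets $I$ and $s\ge\rho$, then it covers a fixed proportion of $2I$.

\begin{lemma}\label{l.gehring}
There is a $p_1=p_1(P,M)>2$ such that, if $I$ has radius $r\le1/2$ and $u$ has Neumann data $g$ over $2\lambda I$, then for $2\le p\le p_1$,
$$\Big(\fint_IN^r(\nabla^mu)^p\Big)^{1/p}\le C\Big(\fint_{2\lambda I}|g|^p\Big)^{1/p}+C\Big(\fint_{T(2\lambda I)}|\nabla^mu|^2\Big)^{1/2}.$$
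If $g=0$, no restriction on $r$ is needed.
\end{lemma}

\begin{proof}
Let $F=N^r(\nabla^mu)$ and $p_0=2n/(n+1)<2$. If $2\lambda I'\subset2I$, then Lemma \ref{l.local}, \eqref{eq.solid} and \eqref{eq.far} give
$$\Big(\fint_{I'}F^2\Big)^{1/2}\le C\Big(\fint_{2\lambda I'}F^{p_0}\Big)^{1/p_0}+C\Big(\fint_{2\lambda I'}|g|^2\Big)^{1/2}.$$
By Gehring's lemma (\cite{Gi}, Chapter V), there is a $p_1>2$ such that
$$\Big(\fint_IF^p\Big)^{1/p}\le C\Big(\fint_{2I}F^2\Big)^{1/2}+C\Big(\fint_{2I}|g|^p\Big)^{1/p},\qquad2\le p\le p_1 .$$
Now apply Lemma \ref{l.local} to $2I$. The last assertion follows by scaling.
\end{proof}

\begin{lemma}\label{l.RH}
Let $p_1\le q<\infty$, with $1/q>1/p_1-1/n$, and put $\lambda'=3\lambda^2$. If $I$ has radius $r$ and $v$ has zero Neumann data over $\lambda'I$, then
$$\Big(\fint_IN^r(\nabla^{m-1}v)^q\Big)^{1/q}\le C\Big(\fint_{T(\lambda'I)}|\nabla^{m-1}v|^2\Big)^{1/2}.$$
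\end{lemma}

\begin{proof}
We may take $I=I(0,1)$, so that $T(6\lambda I)\subset D_{6\lambda}$ and $D_{12\lambda}\subset T(\lambda'I)$. Put $A=\|\nabla^{m-1}v\|_{L^2(D_{12\lambda})}$. Subtracting a polynomial of degree at most $m-2$, we may assume that $\|v\|_{W^{m-1,2}(D_{12\lambda})}\le CA$.

Let $\eta=\chi^m$, where $0\le\chi\in C_0^\infty(Z_{12\lambda})$ equals $1$ on $Z_{6\lambda}$. Then $|\partial^\alpha(\eta^2)|\le C\eta$ for $|\alpha|\le m$, so testing the equation with $\eta^2v$ gives $\|\eta Pv\|_{L^2(D)}\le CA$. By \eqref{eq.korn}, applied to $\eta v$, we get $\|\nabla^mv\|_{L^2(D_{6\lambda})}\le CA$. Lemma \ref{l.gehring} now shows that $G\equiv1_{3I}N^3(\nabla^mv)$ satisfies $\|G\|_{p_1}\le CA$.

Let $x_0\in I$ and $|x-x_0|<s<1$. We integrate vertically up to height $1$, where interior estimates apply, and obtain
$$\big|\nabla^{m-1}v|_s(x)\big|\le CA+\int_s^1\big|\nabla^mv|_\tau(x)\big|\,d\tau\le CA+C\int_0^1\Big(\fint_{I(x_0,2\tau)}G\Big)\,d\tau .$$
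By Young's inequality, the $L^q(dx_0)$ norm of the inner average is at most $C\tau^{n/q-n/p_1}\|G\|_{p_1}$. This is integrable over $(0,1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
We first prove a priori estimates in smooth domains, and then pass to the limit.

\smallskip
\emph{Step 1: preliminaries.} Let $\Omega_i\uparrow\Omega$ be the smooth approximating domains of \cite{V84}, Theorem 1.12. They are given by graphs with a common Lipschitz bound $M$, in a fixed finite family of coordinate systems. There are homeomorphisms $\partial\Omega\to\partial\Omega_i$ that tend uniformly to the identity and have Jacobians bounded above and below. Condition \eqref{eq.AS} is invariant under rotations, and we let $p_1$ be the least of the exponents that Lemma \ref{l.gehring} gives in these coordinate systems. We shall prove the theorem whenever
\begin{equation}\label{eq.range}
1<p\le p_1,\qquad\frac1p+\frac1{p_1}<1+\frac1n .
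\end{equation}
Since $p_1>2$, this contains the stated range for some $\epsilon>0$.

Fix a non-zero $\theta\geq 0$ in $C_0^\infty(\Omega_1)$, and let $\mathcal{F}=\theta\ker P$. Then, uniformly in $i$,
\begin{equation}\label{eq.coercive}
\|u\|_{W^{m,2}(\Omega_i)}\le C\|Pu\|_{L^2(\Omega_i)}\qquad\text{if }u\perp\mathcal{F}\text{ in }L^2 .
\end{equation}
Otherwise there would be functions orthogonal to $\mathcal{F}$, of norm one, for which the right side tends to zero. A subsequence of their Stein extensions would converge in $L^2_{loc}$. On the limiting domain, the limit would belong to $\ker P$ and be orthogonal to $\mathcal{F}$, and so would vanish. This contradicts \eqref{eq.korn}.

Until the end of Step 3 we write $\Omega$ for $\Omega_i$, and all constants are independent of $i$. For a bounded functional $\ell$ on $W^{m,2}(\Omega)$, let $f_\ell$ be the element of $\mathcal{F}$ such that $\iint f_\ell\cdot\phi=\ell(\phi)$ for $\phi\in\ker P$. By \eqref{eq.coercive} there is a unique $u=\mathcal{G}\ell$, orthogonal to $\mathcal{F}$, with
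\begin{equation}\label{eq.G}
E(u,\phi)=\ell(\phi)-\iint f_\ell\cdot\phi\,dX,\qquad\phi\in W^{m,2}(\Omega).
\end{equation}
If $\ell=\ell_g$, then each derivative of $f_\ell$ is bounded by $C\|g\|_1$. If $g$ is also smooth, then $\mathcal{G}\ell_g\in C^\infty(\overline\Omega)$, by the classical regularity theory for coercive forms in smooth domains (\cite{Ni}; \cite{Mo}, Chapter 6).

We cover $\partial\Omega$ by boundedly many graph pieces, each lying over $\frac12I_0$ for a ball $I_0$ of a fixed small radius $r_0$. We take $r_0$ so small that, in all the regions used below, $\Omega$ coincides with a graph domain and $\theta=0$. By the usual change of aperture, $\|N^{r_0}F\|_{L^p(4I_0)}\le C\|N_*F\|_p$, and
\begin{equation}\label{eq.patch}
\|N_*F\|_p\le C\sum_{I_0}\|N^{r_0}F\|_{L^p(I_0)}+C\sup_{\dist(X,\partial\Omega)>cr_0}|F(X)| .
\end{equation}

\smallskip
\emph{Step 2: the case $2\le p\le p_1$.} Let $g$ be smooth and $u=\mathcal{G}\ell_g$. By \eqref{eq.coercive} and the trace theorem, $\|u\|_{W^{m,2}(\Omega)}\le C\|g\|_2$. Lemma \ref{l.gehring}, interior estimates and \eqref{eq.patch} then give
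\begin{equation}\label{eq.apriori}
\|N_*(\nabla^m\mathcal{G}\ell_g)\|_p\le C\|g\|_p .
\end{equation}

\smallskip
\emph{Step 3: the case $p<2$.} For a smooth array $h$ on $\partial\Omega$, define
$$\ell^h(\phi)\equiv\int_{\partial\Omega}h\cdot\nabla_\tau\nabla^{m-1}\phi\,d\sigma,\qquad v\equiv\mathcal{G}\ell^h .$$
Integration by parts on $\partial\Omega$ shows that $\ell^h=\ell_{g'}$ for a smooth $g'$ supported in the support of $h$. Hence $v\in C^\infty(\overline\Omega)$. For smooth $g$ and $u=\mathcal{G}\ell_g$, \eqref{eq.G} gives
\begin{equation}\label{eq.dual}
\ell_g(v)=E(u,v)=\ell^h(u).
\end{equation}
By Step 2, the right side is at most $C\|h\|_2\|g\|_2$. Therefore
\begin{equation}\label{eq.v2}
\sum_{j\le m-1}\|\nabla^jv\|_{L^2(\partial\Omega)}\le C\|h\|_2 .
\end{equation}
Now apply \eqref{eq.g2} to $v$, for which $\mathcal{M}v=\ell^h-f_{\ell^h}$, and convolve with $\Gamma$. Since $\ell^h=\mathcal{E}_m(\nu\otimes h)$, this expresses $\nabla^{m-1}v$ as a function bounded by $C\|h\|_1$, plus potentials with kernels $\nabla^{2m-1}\Gamma$ and densities bounded by $C(|h|+|\nabla^{m-1}v|)$. By Theorem \ref{t.CMM} and \eqref{eq.v2},
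\begin{equation}\label{eq.Nv}
\|N_*(\nabla^{m-1}v)\|_2\le C\|h\|_2 .
\end{equation}

By \eqref{eq.range}, we can choose $q>p'$ as in Lemma \ref{l.RH}. We check the hypotheses of Lemma \ref{l.shen} for $F=N^{r_0}(\nabla^{m-1}v)$ on $4I_0$. Given a small ball $I$, use a smooth cutoff to write $h=h_1+h_2$, where $|h_1|\le|h|$, $h_1$ is supported over $3\lambda'I$, and $h_2$ vanishes over $2\lambda'I$. For $j=1,2$ let $F_j=N^{r_0}(\nabla^{m-1}\mathcal{G}\ell^{h_j})$. Then $F\le F_1+F_2$ and $F_2\le F+F_1$. By \eqref{eq.Nv},
$$\int_{4I_0}F_1^2\le C\int_{3\lambda'I}|h|^2 .$$
The function $\mathcal{G}\ell^{h_2}$ has zero Neumann data over $\lambda'I$. So Lemma \ref{l.RH} and \eqref{eq.far} give
$$\Big(\fint_IF_2^q\Big)^{2/q}\le C\fint_{\lambda'I}F_2^2\le C\fint_{3\lambda'I}\big(F^2+|h|^2\big).$$
Lemma \ref{l.shen} and \eqref{eq.Nv} now yield $\|\nabla^{m-1}v\|_{L^{p'}(\partial\Omega)}\le C\|h\|_{p'}$. The lower derivatives of $v$ obey the same bound, by \eqref{eq.v2} and Poincar\'e's inequality on the boundary. Returning to \eqref{eq.dual} and taking the supremum over $h$, we obtain
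$$\|\nabla_\tau\nabla^{m-1}u\|_{L^p(\partial\Omega)}\le C\|g\|_p .$$

Finally, apply \eqref{eq.g1} to $u$, with $\mathcal{M}u=\ell_g-f_{\ell_g}$, and convolve with $\Gamma$. Theorem \ref{t.CMM} controls the terms with density $\nabla_\tau\nabla^{m-1}u$ or $g_\gamma$, $|\gamma|=m-1$. For $|\gamma|<m-1$, the kernel acting on $g_\gamma$ is $O(|X|^{1/2-n})$ on bounded sets, by \eqref{eq.Gamma}. The non-tangential maximal function of such a term is dominated by the Hardy--Littlewood maximal function of $g$. The term containing $f_{\ell_g}$ is bounded by $C\|g\|_1$. Thus \eqref{eq.apriori} holds for every $p$ in the range \eqref{eq.range}.

\smallskip
\emph{Step 4: existence.} We return to the Lipschitz domain $\Omega$, and to $g$ as in the theorem. Push the measures $g_\gamma\sigma$ forward to $\partial\Omega_i$ and smooth their densities. This produces smooth arrays $g^i$ with $\|g^i\|_p\le C\|g\|_p$ and $\ell_{g^i}(\phi)\to\ell_g(\phi)$ for every smooth $\phi$. Since $\ell_g$ vanishes on $\ker P$, we have $f_{\ell_{g^i}}\to0$.

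Let $u_i=\mathcal{G}\ell_{g^i}$ in $\Omega_i$. By \eqref{eq.apriori} and \eqref{eq.solid}, the functions $1_{\Omega_i}\nabla^mu_i$ are bounded in $L^{s}$, where $s=p(n+1)/n$. Subtract polynomials of degree less than $m$ and pass to a subsequence. Then $u_i\to u$ in $C^\infty_{loc}(\Omega)$, and $1_{\Omega_i}\nabla^mu_i\to\nabla^mu$ weakly in $L^s(\Omega)$. The limit of \eqref{eq.G} is the identity in \eqref{Np}.

Let $\Sigma\subset\Omega$ be compact. For large $i$, the part in $\Sigma$ of each approach region of $\Omega$ lies in the region of aperture $2\kappa$ at the corresponding point of $\partial\Omega_i$. Hence $\|N_*(1_\Sigma\nabla^mu)\|_p\le C\|g\|_p$, with $C$ independent of $\Sigma$. Monotone convergence gives \eqref{eq.main}.

\smallskip
\emph{Step 5: uniqueness.} Let $u$ solve \eqref{Np} with zero data. By \eqref{eq.solid}, $u\in W^{m,s}(\Omega)$. Let $\psi\in C_0^\infty(\Omega)$ be orthogonal to $\ker P$, and put $z=\Gamma*\psi$. Integrating by parts $m$ times, we find a bounded array $g'$ such that
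$$E(z,\phi)=\iint_\Omega\psi\cdot\phi\,dX+\ell_{g'}(\phi)$$
for all smooth $\phi$. In particular, $\ell_{g'}$ vanishes on $\ker P$. Subtract from $z$ the solution with data $g'$ that Step 4 provides for the exponent $p_1$. The difference $v$ lies in $W^{m,s_1}(\Omega)$, where $s_1=p_1(n+1)/n$, and satisfies $E(v,\phi)=\iint\psi\cdot\phi$ for smooth $\phi$.

By \eqref{eq.range}, $1/s+1/s_1<1$. Smooth functions are dense in both Sobolev spaces, so each of $u$ and $v$ may be used as a test function for the other. Therefore
$$\iint_\Omega\psi\cdot u\,dX=E(v,u)=0 .$$
This holds for every $\psi\in C_0^\infty(\Omega)$ orthogonal to the finite dimensional space $\ker P$, and so $u\in\ker P$.
\end{proof}

\end{document}
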